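\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mane}{Theorem (Ma\~n\'e)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Almost every contracting Lorenz map is regular or stochastic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map is non-statistical if its empirical measures diverge on a set of positive Lebesgue measure. Talebi asked whether such maps can fill a positive measure set of parameters in a natural finite-dimensional family. We answer this for contracting Lorenz maps, a class known to contain non-statistical maps. In every monotone family with non-positive Schwarzian derivative, and for arbitrary real critical orders greater than one, almost every map is regular or stochastic: almost every orbit either converges to one of at most two attracting cycles, or equidistributes for a single absolutely continuous invariant measure. This is the analogue for Lorenz maps of Lyubich's theorem on the quadratic family. It also shows that infinitely renormalizable maps and maps with wandering intervals have measure zero. The proof uses neither complex methods nor renormalization.
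\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes the statistics of almost every contracting Lorenz map. Recall that a map $f$ is \emph{non-statistical} if the empirical measures $e_n^f(x)=\frac1n\sum_{i<n}\delta_{f^i(x)}$ diverge for a set of points $x$ of positive Lebesgue measure. The \emph{basin} of a measure $\mu$ is the set of $x$ with $e_n^f(x)\to\mu$.

Talebi \cite{Tal} showed that non-statistical maps are Baire generic wherever statistical instability persists. He asked whether they can also be large in measure, in a reasonable finite-dimensional family. This is a form of Takens' last problem \cite{Tak}; see \cite{Ber} for a survey of the known examples. The answer can be positive when a degeneracy is built into the family, as with neutral fixed points \cite{CL}. For families that unfold their bifurcations, Palis' conjecture \cite{Pal} predicts a negative answer.

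The model result is Lyubich's theorem that almost every real quadratic map is regular or stochastic \cite{Lyu}. It has been extended to other unimodal families \cite{ALM,BSS,ALS}. These proofs pass through complex dynamics and require an even integer critical order. We prove the corresponding theorem for the one-dimensional maps of contracting Lorenz flows.

\subsection{Contracting Lorenz maps}

\begin{definition}
A \emph{(contracting) Lorenz map} is a $C^3$ map $f:[-1,1]\setminus\{0\}\to[-1,1]$ with the following properties.
\begin{itemize}
\item $f'>0$, and the Schwarzian derivative satisfies $Sf\le0$.
\item $f(\pm1)=\pm1$ and $f'(\pm1)>1$. Moreover $f(x)>x$ on $(-1,0)$ and $f(x)<x$ on $(0,1)$.
\item The \emph{singular values} $v_\pm=f(0^\pm)$ satisfy $-1<v_+<0<v_-<1$.
\item There are $\alpha_\pm>1$ such that $f'(x)/|x|^{\alpha_\pm-1}$ is bounded away from $0$ and $\infty$ for $\pm x>0$.
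\end{itemize}
A family $(f_t)$ of Lorenz maps, with $t$ in an open interval, is \emph{monotone} if:
\begin{itemize}
\item each branch is a $C^1$ function of $(t,x)$ up to $x=0$, with $\partial_tf_t(x)>0$ for $|x|<1$;
\item $t\mapsto\log f_t'(x)$ is locally Lipschitz, uniformly in $x$.
\end{itemize}
\end{definition}

\begin{mainthm}\label{A}
In every monotone family of Lorenz maps, for Lebesgue almost every $t$, exactly one of the following holds.
\begin{itemize}
\item $f_t$ is \emph{regular}: it has one or two hyperbolic attracting cycles, and they attract Lebesgue almost every point.
\item $f_t$ is \emph{stochastic}: it has an ergodic absolutely continuous invariant probability measure $\mu$ whose basin has full Lebesgue measure. Moreover $\mu([-\rho,\rho])=O(\sqrt\rho)$.
\end{itemize}
\end{mainthm}

No genericity assumption is made on the family. Every Lorenz map $f$ belongs to a monotone family, namely $M_t\circ f$ for small $t$, where $M_t$ is the flow of $(1-x^2)\partial_x$. The theorem also applies to the standard family
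\[
f_{a,b}(x)=\begin{cases}a-(a+1)|x|^{\alpha_-},&x<0,\\ -b+(b+1)x^{\alpha_+},&x>0,\end{cases}
\qquad (a,b)\in(0,1)^2 .
\]

\begin{corollary}\label{cor}
Consider a monotone family, or the family $f_{a,b}$ with any $\alpha_\pm>1$. Almost every map in the family is regular or stochastic. The parameters for which the map is non-statistical, has a wandering interval, or is infinitely renormalizable form a set of measure zero.
\end{corollary}

\begin{remark}
The exceptional set cannot be removed. For $\alpha_\pm=2$ we have $|f_{a,a}^n(x)|=|q^n(x)|$, where $q(x)=a-(a+1)x^2$. So the quadratic maps of Hofbauer and Keller \cite{HK} give non-statistical Lorenz maps. Martens and Winckler \cite{MW} found infinitely renormalizable Lorenz maps without physical measure, and Alves and Khan \cite{AK} proved statistical instability for contracting Lorenz flows.
\end{remark}

To our knowledge, earlier results on typical parameters are of two kinds. The first is perturbative. Rovella \cite{Rov} and Metzger \cite{Met} obtain a positive measure set of stochastic maps near a map with preperiodic singular values. The second concerns maps that have a rotation number. \'Swi\k{a}tek \cite{Swi}, for critical circle maps, and Veerman \cite{Vee}, for circle maps with a flat interval, show that irrational rotation numbers have measure zero. The attractors of an individual Lorenz map are studied in \cite{KSP,BPP}. Lyubich's strategy is hard to follow here, because the geometry of Lorenz renormalizations can degenerate \cite{MW2}.

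\subsection{Backward contraction, and its connection to the parameter space}

Write $B_\rho=(-\rho,\rho)$. We say that $f^n$ is \emph{defined} on an interval if no point of the interval hits $0$ before time $n$. The next notion adapts one of Rivera-Letelier \cite{RL}.

\begin{definition}
A Lorenz map $f$ is \emph{backward contracting} if for every $K$ the following holds for all small $\rho>0$. Whenever $n\ge1$ and $f^n$ is defined on $(0,x)$ or on $(-x,0)$ and maps this interval into $B_\rho$, we have $x\le\rho/K$.
\end{definition}

\begin{mainthm}\label{B}
In every monotone family, almost every map is backward contracting and has no neutral periodic orbit.
\end{mainthm}

\begin{mainthm}\label{C}
A backward contracting Lorenz map with no neutral periodic orbit is regular or stochastic.
\end{mainthm}

Theorem \ref{B} is the main contribution. Both branches of $f_t$ preserve orientation, so the effects of a change of parameter add up along an orbit without cancellation. Suppose a singular orbit returns near $0$ with bounded derivative, along a branch with some Koebe space. Then a definite proportion of the nearby parameters have a new attracting cycle. At a Lebesgue density point this can happen only finitely often.

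The difficulty is that no Koebe space is given in advance. We show that a bad return without space forces an earlier bad return, and we control this descent well enough to reach a contradiction. The use of density points goes back to \cite{Swi,Lyu}, and our parameter estimate is in the spirit of \cite{Tsu,GS}.

Theorem \ref{C} is a version for discontinuous maps of a theorem of Bruin, Rivera-Letelier, Shen and van Strien \cite{BRSS}. We follow their induction, which builds on \cite{NS}. See \cite{CD} for a related result under a summability condition.

\subsection*{Questions}
We do not address Talebi's questions on Newhouse domains. In dimension one, our method leaves the following open.

\smallskip\noindent\textbf{Question.} Does Theorem \ref{A} hold with several singular points, or without the assumption on the Schwarzian derivative?

\smallskip\noindent\textbf{Question.} Is there a substitute for monotonicity that would extend the argument to multimodal families?

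\section{Branches and distortion; the setting}

We write $|A|$ for Lebesgue measure. The letter $C$, and the constants implicit in $\asymp$, depend only on the map (or on the family near the given parameter) unless we say otherwise. A \emph{cycle} is a periodic orbit in $(-1,1)$. Every interval containing $[v_+,v_-]$ is forward invariant, and every orbit in $(-1,1)$ enters $[v_+,v_-]$.

Replacing $f_t(x)$ by $-f_{-t}(-x)$ preserves our hypotheses, so every statement has a mirror image. We state results for the right side of $0$ and put $\alpha=\alpha_+$. For $0<x\le1$,
\begin{equation}\label{flat}
|f((0,x))|\asymp|f((x/2,x))|\asymp xf'(x)\asymp x^\alpha .
\end{equation}
A subinterval $T'\subset T$ has \emph{space} $\sigma$ in $T$ if both components of $T\setminus T'$ have length at least $\sigma|T'|$.

\begin{lemma}[Koebe]\label{koebe}
Let $G:D\to T=(l,r)$ be a diffeomorphic restriction of an iterate of $f$, and put $\gamma=G'\circ G^{-1}$. Then $\sqrt\gamma$ is concave, and for $l<\xi<\xi'<r$,
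\begin{equation}\label{K}
\Big(\frac{r-\xi'}{r-\xi}\Big)^2\le\frac{\gamma(\xi')}{\gamma(\xi)}\le\Big(\frac{\xi'-l}{\xi-l}\Big)^2 .
\end{equation}
If $T'$ has space $\sigma$ in $T$, then $|(\log\gamma)'|\le2/(\sigma|T'|)$ on $T'$. If moreover $\sigma\ge2$, then $G^{-1}(T')$ has space $\sigma/32$ in $D$.
\end{lemma}

\begin{proof}
For $h=G^{-1}$ we have $\sqrt\gamma=(h')^{-1/2}$ and $((h')^{-1/2})''=-\frac12(h')^{-1/2}Sh\le0$. A positive concave function satisfies the square root of \eqref{K}, and the bound on $(\log\gamma)'$ follows. For the last claim, enlarge $T'$ by $\sigma|T'|/2$ on each side. On the enlarged interval $\gamma$ varies by a factor of at most $16$.
\end{proof}

\begin{lemma}[Singer]\label{singer}
The basin of a hyperbolic attracting cycle contains a one-sided neighborhood of $0$. So there are at most two such cycles.
\end{lemma}

\begin{proof}
Let $q$ be an attracting point of period $n$. Let $J\ni q$ be the maximal interval on which $f^n$ is defined and moves every point $x\ne q$ towards $q$. Each endpoint of $J$ is either a preimage of $0$ or a fixed point of $f^n$ with multiplier at least $1$. If both were of the second kind, concavity of $\sqrt\gamma$ would give $(f^n)'(q)\ge1$. So some iterate of $J$ has $0$ as an endpoint.
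\end{proof}

For the rest of this section we assume that the orbits of $v_\pm$ never hit $0$. For $n\ge1$ put $c_n=f^{n-1}(v_+)$. Let $D_n\subset(-1,1)$ be the maximal open interval around $v_+$ on which $f^{n-1}$ is defined, and put
\[
G_n=f^{n-1}|_{D_n},\qquad T_n=G_n(D_n)=(l_n,r_n),\qquad\gamma_n=G_n'\circ G_n^{-1}.
\]
Let $(0,a_n)$ be the maximal interval with left endpoint $0$ on which $f^n$ is defined. The map $F_n=G_n\circ f$ extends to a homeomorphism $[0,a_n]\to[c_n,r_n]$. The corresponding objects for the left side carry a tilde; for instance $\tilde c_n=f^{n-1}(v_-)$.

\begin{definition}
We call $n$ a \emph{return time} if $l_n<0<c_n$, and a \emph{cutting time} if $c_n<0<r_n$. For a cutting time we put $R_n=|c_n|$, and define $x_n<z_n$ by
\[
F_n(x_n)=c_n/2,\qquad F_n(z_n)=0 .
\]
For a left cutting time $q$ this reads $\tilde R_q=\tilde c_q>0$ and $\tilde F_q(-\tilde x_q)=\tilde c_q/2$.
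\end{definition}

\begin{lemma}\label{ends}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] If $l_n\ne-1$, then $n=m+p$, where $m\ge1$ and $p$ is a return time, and
\[l_n=c_m,\qquad r_m\ge r_n,\qquad F_n=F_m\circ F_p\ \text{ on }[0,a_n).\]
\item[(ii)] We have $n=q+k$, where $q\ge1$ and $k$ is a cutting time, and
\[r_n=\tilde c_q,\qquad\tilde T_q\supset T_n,\qquad z_k=a_n,\qquad F_n=\tilde F_q\circ F_k\ \text{ on }[0,a_n).\]
\end{enumerate}
\end{lemma}

\begin{proof}
If the left endpoint of $D_n$ is not $-1$, then it lies in $D_p$ and is sent to $0$ by $G_p$, for some $p<n$. So $G_p(D_n)$ is an interval with left endpoint $0$ on which $f^{n-p}$ is defined. This gives (i). Since $D_n\subset(-1,0)$, the right endpoint of $D_n$ is always a preimage of $0$, and (ii) follows in the same way.
\end{proof}

\begin{lemma}\label{notrap}
Suppose that $v_+$ is not attracted to a cycle. If $c_p>0$, then $F_p(x)>x$ on $[0,a_p]$. The itinerary of $0^+$, that is, the sequence of signs along its orbit, is not periodic.
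\end{lemma}

\begin{proof}
If $F_p(x)\le x$ for some $x<a_p$, then $F_p^j(0)$ increases to a periodic point, which is excluded. So $r_p\ge a_p$. Equality is impossible, because $r_p$ lies on the orbit of $v_-$ and $a_p$ is a preimage of $0$. If the itinerary had period $p$, then $c_p>0$ and $F_p^j(0)$ would stay in $[0,a_p)$ forever. This contradicts the first claim.
\end{proof}

\begin{lemma}\label{mid}
If $n$ is a cutting time, $0<\sigma\le1$ and $F_n(x)\le-\sigma R_n$, then $x\le C\sigma^{-2}x_n$.
\end{lemma}

\begin{proof}
We may assume $x>x_n$. Since $r_n>0$, \eqref{K} gives $\gamma_n(\xi)\le\sigma^{-2}\gamma_n(\xi')$ for $c_n\le\xi\le\xi'\le-\sigma R_n$. The interval $F_n((x_n,x))$ is no longer than $F_n((0,x_n))$. Hence $|f((x_n,x))|\le\sigma^{-2}|f((0,x_n))|$, and \eqref{flat} concludes.
\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection{Typical parameters}
Let $X_P$ be the set of $t$ for which $f_t$ has no cycle of period greater than $P$ with multiplier at most $1$. We call $t_0$ \emph{typical} if:
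\begin{itemize}
\item the singular orbits of $f_{t_0}$ never hit $0$;
\item $f_{t_0}$ has no neutral cycle;
\item $t_0$ is a Lebesgue density point of some $X_P$.
\end{itemize}

\begin{lemma}\label{typ}
Almost every parameter is typical.
\end{lemma}

\begin{proof}
We have $\partial_tf_t^n(x)>0$ wherever it is defined and $|x|<1$, including at $x=0^\pm$. So the first condition fails only on a countable set. For the same reason, the set $\{f_t^n(x)=x\}$ is locally a $C^1$ graph $t=\tau(x)$. Neutral cycles correspond to critical points of $\tau$, so Sard's theorem gives the second condition almost everywhere. By Lemma \ref{singer}, every parameter with no neutral cycle belongs to some $X_P$. The Lebesgue density theorem gives the third condition.
\end{proof}

From now on $t_0$ is typical and $f=f_{t_0}$. We must show that $f$ is backward contracting. We will use the following observation freely. Given $N$, for small $\rho$:
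\begin{itemize}
\item $\overline{B_\rho}$ contains no periodic point with multiplier at most $1$;
\item $|c_n|\le\rho$ implies that $n\ge N$ and that $v_+$ is not attracted to a cycle.
\end{itemize}

\subsection{Moving the parameter}

\begin{lemma}\label{slide}
Let $T'$ be a compact interval with space $\sigma$ in $T_n$, where $n$ is large in terms of $\sigma$. There is $\Sigma\ge n|T'|/2$ with the following property. Let $x\in[0,a_n)$ satisfy $F_n(x)\in T'$, and put $F^s(x)=f^n_{t_0+s}(x)$. As $s$ moves away from $0$ in either direction, the first $n$ symbols of the itinerary of $x$ do not change before $F^s(x)$ leaves $T'$. Up to that moment,
\[
\partial_sF^s(x)\asymp\Sigma\qquad\text{and}\qquad(F^s)'(x)\asymp F_n'(x),
\]
with constants depending only on $\sigma$.
\end{lemma}

\begin{proof}
Put $H_0=F_n$. For $1\le k\le n$ let $H_k$ be the restriction of $f^{n-k}$ to $f^{k-1}(D_n)$, which is a diffeomorphism onto $T_n$. Put
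\[
d_k=|T'|/|H_k^{-1}(T')|\ge|T'|/2,\qquad\Sigma=d_1+\dots+d_n .
\]
By Lemma \ref{koebe}, $H_k'\asymp d_k$ on $H_k^{-1}(T')$.

Let $g=f_{t_0+s}$, $u_k=g^k(x)$ and $\xi_k=H_k(u_k)$. Then $\xi_0=F_n(x)$, $\xi_n=F^s(x)$ and $\xi_{k-1}=H_k(f(u_{k-1}))$. Consider the maximal interval of small $s$ on which all the $\xi_k$ are defined and $\xi_n\in T'$.

The points $u_k$ stay in a fixed compact subset of $(-1,1)$, so $u_k-f(u_{k-1})$ has the sign of $s$ and size $\asymp|s|$. Hence the sequence $\xi_k$ is monotone, and it lies in $T'$. It follows that $|\xi_k-\xi_{k-1}|\asymp|s|d_k$. Summing, $|s|\Sigma\le C|T'|$, so $n|s|\le C$. In particular $s$ stays small. Since each $u_k$ stays in a compact subset of the domain of $H_k$, the interval of $s$ can end only when $\xi_n$ reaches $\partial T'$.

By the chain rule and Lemma \ref{koebe},
\[
\frac{g'(u_j)H_{j+1}'(u_{j+1})}{H_j'(u_j)}
=\frac{g'(u_j)}{f'(u_j)}\cdot\frac{H_{j+1}'(u_{j+1})}{H_{j+1}'(f(u_j))}
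=\exp O\Big(|s|+\frac{|\xi_{j+1}-\xi_j|}{|T'|}\Big).
\]
Multiplying over $k\le j<n$ gives $(g^{n-k})'(u_k)\asymp H_k'(u_k)$. For $k=0$ this is the second claim. The first claim follows from
\[
\partial_sF^s(x)=\sum_{k=1}^n(g^{n-k})'(u_k)\,\partial_tf_t(u_{k-1})\big|_{t=t_0+s}\asymp\Sigma .\qedhere
\]
\end{proof}

The next lemma is the only place where we use that $t_0$ is a density point.

\begin{lemma}\label{por}
Suppose that $v_+$ is not attracted to a cycle. Given $K\ge1$ and $0<\varepsilon\le1$, the following hold for all large $n$.
\begin{enumerate}
\item[(a)] If $n$ is a cutting time with $l_n\le-(1+\varepsilon)R_n$ and $r_n\ge\varepsilon R_n$, then $x_n<R_n/K$.
\item[(b)] If $n$ is a return time, $0<y<a_n$ and $r_n\ge(1+\varepsilon)F_n(y)$, then $F_n(y)>Ky$.
\item[(c)] If $n$ is a return time, $0<y<a_n$ and $yF_n'(y)\ge F_n(y)/4$, then $F_n(y)>Ky$.
\end{enumerate}
\end{lemma}

\begin{proof}
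In the proofs of (a) and (b), constants may depend on $K$ and $\varepsilon$ but not on $n$. Call $s$ \emph{trapping} if, for some $x>0$, the points of $[0,x]$ keep the first $n$ symbols of their itinerary, $F^s(0)>0$, and $F^s(x)\le x$. We show that if (a) or (b) fails for $n$, then there is $\eta_n\le C/n$ such that $[-\eta_n,\eta_n]$ contains an interval of trapping parameters of length at least $\eta_n/C$.

This suffices. For a trapping $s$, the least fixed point of $F^s$ in $(0,x]$ has multiplier at most $1$. Its itinerary repeats the first $n$ symbols of the $f$-itinerary of $0^+$. By Lemma \ref{notrap}, its period exceeds $P$ when $n$ is large. So $t_0+s\notin X_P$, and failure for infinitely many $n$ would contradict the density of $X_P$ at $t_0$.

\smallskip
(a) Put $R=R_n$ and suppose $x_n\ge R/K$. Take $T'=[-R,\varepsilon R/2]$. On $T'$ we have $\gamma_n\asymp R/x_n^\alpha\le CR^{1-\alpha}$. By Lemma \ref{slide},
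\[
(F^s)'(x)\le C(x/R)^{\alpha-1}\qquad\text{for }0<x\le x_n,
\]
as long as $F^s(x)\in T'$. Fix $\theta<\min(1/K,\varepsilon/2)$ so that this bound is at most $1/2$ for $x\le\theta R$.

Increase $s$ from $0$. While $F^s(0)\le\theta R/2$ we have $F^s(\theta R)\le\theta R$, so no point of $[0,\theta R]$ has left $T'$. Every $s$ with $0<F^s(0)<\theta R/2$ is therefore trapping. These $s$ form an interval of length $\asymp R/\Sigma$, within distance $CR/\Sigma\le C/n$ of $0$.

\smallskip
(b) Suppose $F_n(y)\le Ky$, and recall that $F_n(y)>y$. Define $y^+$ by $F_n(y^+)=(1+\varepsilon/2)F_n(y)$. Apply Lemma \ref{slide} with $T'=[y,F_n(y^+)]$. As $s$ decreases from $0$, and as long as $F^s(y)\ge y$, the points of $[y,y^+]$ keep their itinerary and
\[
F^s(y^+)-F^s(y)\ge y/C,\qquad F^s(y^+)\le Cy .
\]

Suppose that at such an $s$ the points of $[0,y]$ also keep their itinerary, and that $F^s(0)>0$. Apply the left inequality of \eqref{K} to $f_{t_0+s}^{n-1}$ on $f_{t_0+s}((0,y^+))$. It shows that the derivative of this map on the image of $(0,y/2)$ is at most $C$ times its average on the image of $(y/2,y)$. By \eqref{flat} we get $(F^s)'(x)\le C(x/y)^{\alpha-1}$ for $x\le y/2$. So there is a constant $\theta\in(0,1/2)$ such that, for all such $s$,
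\begin{equation}\label{quarter}
F^s(\theta y)\le F^s(0)+\theta y/4 .
\end{equation}
At $s=0$, \eqref{quarter} and Lemma \ref{notrap} give $c_n>3\theta y/4$.

Now apply Lemma \ref{slide} with $T'=[\theta y/2,F_n(y)]$, which has definite space because $l_n<0$. As $s$ decreases, the points of $[0,y]$ keep their itinerary until $F^s(0)=\theta y/2$. Every $s$ with $\theta y/2<F^s(0)<3\theta y/4$ is trapping. Indeed, either $F^s(y)<y$, or \eqref{quarter} applies and gives $F^s(\theta y)<\theta y$. These $s$ form an interval of length $\asymp y/\Sigma$, within distance $Cy/\Sigma\le C/n$ of $0$.

\smallskip
(c) If $F_n(y/2)\ge F_n(y)/2$, then \eqref{K} and $l_n<0$ give $\gamma_n\ge\gamma_n(F_n(y))/4$ on $F_n([y/2,y])$. By \eqref{flat},
\[
F_n(y)-F_n(y/2)\ge yF_n'(y)/C\ge F_n(y)/4C .
\]
So in every case $r_n\ge(1+\varepsilon_0)F_n(y/2)$, where $\varepsilon_0>0$ depends only on $f$. Apply (b) at the point $y/2$, with $2K$ in place of $K$.
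\end{proof}

\subsection{Removing the assumption of Koebe space}

\begin{proposition}\label{cut}
For every $\beta\in(0,1]$, all cutting times with $R_n$ small enough satisfy $x_n<\beta R_n$. The same holds on the left side.
\end{proposition}

The proof iterates the following lemma.

\begin{lemma}\label{round}
Given $\beta\in(0,1]$, there are $\rho_1,\lambda>0$ with the following property. If $n$ is a cutting time with $R_n\le\rho_1$ and $x_n\ge\beta R_n$, then one of three alternatives holds.
\begin{enumerate}
\item[(I)] There is a cutting time $n'<n$ with $R_{n'}\le2R_n$, $x_{n'}\ge R_{n'}$, $z_{n'}\ge z_n$ and
\[x_{n'}/R_{n'}^2\ge x_n/R_n^2 .\]
\item[(II)] There is a cutting time $n'<n$ with $R_{n'}\le2R_n$, $x_{n'}\ge R_{n'}$, $z_{n'}\ge z_n+\lambda$ and
\[x_{n'}\ge x_n/C .\]
\item[(III)] There is a left cutting time $q<n$ with $\tilde R_q<R_n$ and $\tilde x_q\ge2\tilde R_q$.
\end{enumerate}
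\end{lemma}

\begin{proof}
Put $R=R_n$. We may assume that $v_+$ is not attracted to a cycle. We fix below a small $\varepsilon>0$ that depends only on $f$. The number $\rho_1$ is chosen last.

\smallskip
\emph{Step 1: following the left endpoints.} Put $m_0=n$ and $y_0=x_n$. Suppose that the cutting time $m_j$ has been defined, and let $\varepsilon_j=(c_{m_j}-l_{m_j})/R_{m_j}$. If $\varepsilon_j\ge\varepsilon$, we stop. Otherwise Lemma \ref{ends}(i) gives $m_j=m_{j+1}+p_{j+1}$, where $p_{j+1}$ is a return time and $m_{j+1}$ is a cutting time with $R_{m_{j+1}}=(1+\varepsilon_j)R_{m_j}$. Put
\[
y_{j+1}=F_{p_{j+1}}(y_j),\qquad\kappa_{j+1}=y_jF_{p_{j+1}}'(y_j)/y_{j+1}.
\]
If $\kappa_{j+1}\ge1/4$, we stop at $j+1$. Throughout, $F_{m_j}(y_j)=-R/2$. By Lemma \ref{notrap}, both $y_j$ and $z_{m_j}$ increase with $j$.

We claim that $R_{m_j}\le2R$ up to and including the stop. Put $A_j=y_jF_{m_j}'(y_j)/R$. By \eqref{flat}, $A_j\asymp\gamma_{m_j}(-R/2)\,y_j^\alpha/R$. By the chain rule, $A_{j+1}=A_j/\kappa_{j+1}$.

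Since $r_n>0$, \eqref{K} gives $\gamma_n\le4\gamma_n(-R/2)$ on $[-R,-R/2]$. This interval is $F_n([0,y_0])$, so $A_0\ge1/C$. Therefore $A_j\ge4^j/C$ at every index $j$ at which we do not stop.

At such an index, if $R_{m_j}\le2R$, the other half of \eqref{K} gives
\[
\gamma_{m_j}\ge(\varepsilon_j/4)^2\gamma_{m_j}(-R/2)\qquad\text{on }[c_{m_j},-R/2]=F_{m_j}([0,y_j]).
\]
This interval has length at most $2R$, so $\varepsilon_j^2A_j\le C$. Thus $\varepsilon_j\le\min(\varepsilon,C2^{-j})$. We fix $\varepsilon$ so that the product of the numbers $1+\min(\varepsilon,C2^{-j})$ is at most $2$. The claim follows by induction. In particular $l_{m_j}\ne-1$ whenever we apply Lemma \ref{ends}(i).

The times $m_j$ decrease, so we stop at some index $j$. Write $m=m_j$. By Lemma \ref{mid} with $\sigma=1/4$,
\begin{equation}\label{xm}
R\le R_m\le2R,\qquad x_m\ge y_j/C_0\ge x_n/C_0,\qquad z_m\ge z_n,
\end{equation}
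where $C_0$ depends only on $f$.

\smallskip
\emph{Step 2: we stopped because $\kappa_j\ge1/4$.} Let $N$ be such that Lemma \ref{por}(c) holds for times at least $N$, with $K=4C_0/\beta$. By Lemma \ref{notrap} there is $\lambda>0$ such that $F_p(x)\ge x+\lambda$ on $[0,a_p]$ for all return times $p<N$.

If $p_j\ge N$, then $y_j\ge Kx_n$. So $x_m\ge4x_n/\beta$, and (I) holds with $n'=m$. If $p_j<N$, then $z_m\ge z_n+\lambda$ and $x_m\ge\lambda/C_0\ge2\rho_1$. So (II) holds with $n'=m$.

\smallskip
\emph{Step 3: we stopped because $\varepsilon_j\ge\varepsilon$.} Let $\eta\le\min(\varepsilon,1/2)$ be a small number depending on $\beta$, fixed below. By \eqref{xm}, $x_m\ge\beta R_m/2C_0$. If $\rho_1$ is small, Lemma \ref{por}(a) forces
\[
r:=r_m<\eta R_m .
\]
Write $m=q+k$ as in Lemma \ref{ends}(ii), and put $w=R_k$. Then $q$ is a left cutting time with $\tilde R_q=r<R$, and $\tilde F_q$ maps $(-w,0)$ onto $(c_m,r)$.

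The left endpoint of $\tilde T_q$ is at most $c_m-\varepsilon R_m$. By \eqref{K}, $\tilde\gamma_q(\xi')\le C\tilde\gamma_q(\xi)$ for $c_m\le\xi\le\xi'\le r$. Together with \eqref{flat}, this shows that if $\tilde F_q(-u)=r-\Delta$ with $0<u\le w$, then
\begin{equation}\label{power}
u\ge C^{-1}w\,(\Delta/R_m)^{1/\alpha_-}.
\end{equation}
Taking $\Delta=r+R_m/2$ gives $F_k(x_m)\le-w/C$. By Lemma \ref{mid} and \eqref{xm}, $x_k\ge x_n/C_1$, where $C_1\ge1$ depends only on $f$. Also $z_k=a_m>z_m$.

If $w\le\beta R/C_1$, then (I) holds with $n'=k$. Otherwise, \eqref{power} with $\Delta=r/2$ gives
\[
\tilde x_q\ge C^{-1}\beta\,(R_m/r)^{1-1/\alpha_-}\,r\ge C^{-1}\beta\,\eta^{1/\alpha_--1}\,r .
\]
Since $\alpha_->1$, we can fix $\eta$ so that the right side is at least $2r$. Then (III) holds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cut}]
Suppose the proposition fails for $\beta$, and let $\delta>0$ be very small. Among the cutting times of both sides with $R_n\le\delta$ and $x_n\ge\beta R_n$, let $n_0$ be the least. By symmetry we may assume that it is on the right side.

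Apply Lemma \ref{round} to $n_0$, and apply it again to $n'$ for as long as (I) or (II) occurs. Since $z_n$ never decreases and $z_n\le1$, alternative (II) occurs at most $1/\lambda$ times. Each occurrence divides $x_n/R_n^2$ by at most $4C$, and (I) does not decrease this ratio. Hence at every stage
\[
R_n^{-2}\ge x_n/R_n^2\ge(4C)^{-1/\lambda}\beta/\delta .
\]
So $R_n=O(\sqrt\delta)$ throughout, and the lemma remains applicable. The times decrease strictly, so (III) eventually occurs. Let $q$ be the resulting left cutting time, and put $r=\tilde R_q$.

Since $q<n_0$ and $\tilde x_q\ge2r$, the minimality of $n_0$ gives $r>\delta\ge R_{n_0}$. On the other hand, $r$ is smaller than the last value of $R_n$. As $R_n$ at most doubles at each step, some step produced a time $n'$ with
\[
r<R_{n'}\le2r\qquad\text{and}\qquad x_{n'}\ge R_{n'}.
\]
Then $F_{n'}$ maps $(0,r]$ into $[-2r,0)$, and $\tilde F_q$ maps $[-2r,0)$ into $[r/2,r)$. Their composition has a fixed point in $[r/2,r]$ with multiplier at most $1$. This is impossible for small $\delta$.
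\end{proof}

\subsection{End of the proof}

\begin{lemma}\label{E}
Given $K$, the following holds for small $\rho$. If $l_n<0$, $r_n\ge2\rho$ and $-4\rho\le c_n<\rho$, then $F_n^{-1}(\rho)\le\rho/K$.
\end{lemma}

\begin{proof}
If $c_n>0$, apply Lemma \ref{por}(b) with $\varepsilon=1$. If $c_n<0$, then $n$ is a cutting time, and $b=x_n/R_n$ is as small as we wish by Proposition \ref{cut}. At some $\xi\in[c_n,c_n/2]$,
\[
\gamma_n(\xi)\ge R_n/Cx_n^\alpha\ge b^{-\alpha}\rho^{1-\alpha}/C .
\]
By \eqref{K}, $\gamma_n\ge\gamma_n(\xi)/36$ on $[\xi,\rho]$. By \eqref{flat}, $F_n^{-1}(\rho)^\alpha\le Cx_n^\alpha+Cb^\alpha\rho^\alpha\le Cb^\alpha\rho^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{typ} it suffices to treat a typical parameter. Fix $K\ge1$, let $\rho$ be small, and put $x=\rho/K$. Suppose that some $f^n$ with $n\ge1$ is defined on $(0,x)$ or on $(-x,0)$ and maps it into $B_\rho$. Take the least such $n$, and assume by symmetry that the interval is $(0,x)$.

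We first show that $T_n\supset B_\rho$. Suppose $l_n>-\rho$, and write $n=m+p$ as in Lemma \ref{ends}(i). Then $F_m$ maps $(0,F_p(x))$ into $B_\rho$, and $F_p(x)>x$. This contradicts minimality, so $l_n\le-\rho$.

Next write $n=q+k$ as in Lemma \ref{ends}(ii), and put $w=R_k$. Since $F_k((0,x))\subset(-w,0)$, minimality gives $w>\rho$. The map $\tilde F_q$ sends $(-w,0)$ onto $(c_n,r_n)$, and $c_n\ge-\rho$. So minimality also gives $r_n\ge\rho$.

If $r_n\ge2\rho$, then Lemma \ref{E} gives $F_n^{-1}(\rho)<x$, a contradiction. So $\tilde c_q=r_n\in[\rho,2\rho)$, and $\tilde T_q\supset T_n\supset B_\rho$. The mirror image of Lemma \ref{E}, applied with $\rho/2$, gives $y\le\rho/4$ with $\tilde F_q(-y)=-\rho/2$. Also $\tilde F_q(-w)=c_n\ge-\rho$. Therefore
\[
\tilde F_q([-w,-y])\subset[-\rho,-\rho/2]\subset[-w,-y].
\]
This produces a periodic point in $\overline{B_\rho}$ with multiplier at most $1$, which is impossible for small $\rho$.
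\end{proof}

\section{Proof of Theorem \ref{C}}

Let $f$ be backward contracting, with no neutral cycle. The singular orbits never hit $0$. Indeed, if $c_n=0$ then $F_n(x)\asymp x^\alpha$ near $0$, which violates backward contraction.

Let $V\subset(-1,1)$ be an open interval with $f^k(x)\in V$. The \emph{pull-back} of $V$ along the orbit of $x$ is the sequence $U_0,\dots,U_k=V$, where $U_j$ is the maximal interval around $f^j(x)$ on which $f^{k-j}$ is defined and takes values in $V$. Call $j<k$ \emph{singular} if $f(U_j)\ne U_{j+1}$. In that case $U_{j+1}$ contains a singular value, and $0$ is an endpoint of $U_j$. So for every $K$ and all small $\rho$,
\begin{equation}\label{sing}
V\subset B_\rho\ \text{ and }\ j\text{ singular}\quad\Longrightarrow\quad U_j\subset B_{\rho/K}.
\end{equation}
If no time is singular, then $f^k:U_0\to V$ is a diffeomorphism.

\begin{lemma}\label{near}
Given $K$, the following holds for small $\rho$. If an interval $W$ meets $B_\rho$, and some $f^k$ with $k\ge1$ is defined on $W$ and maps it into $B_\rho$, then $|W|\le\rho/K$.
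\end{lemma}

\begin{proof}
Take the least such $k$, and pull back $B_{L\rho}$ along a point of $W$, where $L$ is large. By \eqref{sing} and minimality, no time $0<j<k$ is singular. If $0$ is singular, then \eqref{sing} gives the claim. Otherwise $W$ has space $L/C$ in $U_0$, by Lemma \ref{koebe}. Since $0\notin U_0$ and $W$ meets $B_\rho$, we get $|W|\le C\rho/L$.
\end{proof}

\begin{lemma}\label{nice}
Given $L\ge2$, for small $\rho$ there are $e_+\in(\rho,2\rho)$ and $e_-\in(-2\rho,-\rho)$ such that $f^j(e_\pm)\notin B_{L\rho}$ for all $j\ge1$.
\end{lemma}

\begin{proof}
Put $R=L\rho$ and let $\rho\le|y|<4R$. Suppose there is a first time $k\ge1$ with $f^k(y)\in B_{4R}$, and pull back $B_{4R}$. By \eqref{sing} no time is singular. By Lemma \ref{near}, every $U_j$ with $j<k$ that meets $B_{4R}$ is shorter than $\rho/2$. So $|U_0|<\rho/2$, and $U_j\cap B_R=\emptyset$ for $0<j<k$.

We first find $y^*\in B_{4R}$ whose whole orbit avoids $B_R$. Take $y=3R$. If $y$ never returns to $B_{4R}$, put $y^*=y$. Otherwise let $y^*$ be a fixed point of $f^k:U_0\to B_{4R}$.

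Now take $y=\pm3\rho/2$. If $y$ never returns to $B_{4R}$, put $e_\pm=y$. Otherwise let $e_\pm$ be the point of $U_0$ that $f^k$ sends to $y^*$.
\end{proof}

Let $V\ni0$ be an open interval. If $c_m\in V\subset T_m$, the interval $(0,h_m)$ that $F_m$ maps onto $V\cap(c_m,1)$ is called a \emph{child} of $V$. Children on the left side are defined in the same way.

\begin{lemma}\label{children}
Given $\eta>0$, for small $\rho$ there is an open interval $V$ with $B_\rho\subset V\subset B_{2\rho}$ such that the square roots of the lengths of its children add up to at most $\eta\sqrt\rho$.
\end{lemma}

\begin{proof}
Take $V=(e_-,e_+)$ from Lemma \ref{nice}, with $L$ large. By backward contraction, every child has length $o(\rho)$ as $\rho\to0$. So it suffices to show that $h_{m'}\le h_m/4$ for any two children with $m<m'$.

Put $W=F_m([0,h_{m'}))$. This interval contains $c_m$, and $f^{m'-m}(W)\subset V$. Let $k\le m'-m$ be the first return time of $c_m$ to $V$. The points $e_\pm$ never enter $V$, so $f^k(W)\subset V$.

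Pull back $B_{L\rho}$ along $c_m,\dots,f^k(c_m)$. Then $W\subset U_0\subset V$, because $e_\pm\notin U_0$. By \eqref{sing}, no time $0<j<k$ is singular. If $0$ is singular, then $W\subset B_{\rho/L}$. If it is not, then $W$ has space $L/C$ in $U_0$. In both cases $W$ has space $L/C$ in $V$.

Lemma \ref{koebe}, applied to $G_m$, now gives $|f((0,h_{m'}))|\le(C/L)|f((0,h_m))|$. By \eqref{flat}, $h_{m'}\le h_m/4$ when $L$ is large.
\end{proof}

Put $\omega(u)=(1+\log(1/u))^{-2}$ for $0<u\le1$, with $\omega(0)=0$ and $\omega(u)=1$ for $u\ge1$. For $u\le1$ we have $u\le C\omega(u)$ and $\omega(Cu^{1/\alpha_\pm})\le C'\omega(u)$.

\begin{proposition}\label{ui}
There are $\rho_0,M>0$ such that for all $n\ge0$, all $\rho\le\rho_0$ and all Borel sets $A\subset B_\rho$,
\[
|f^{-n}(A)|\le M\sqrt\rho\;\omega(|A|/2\rho).
\]
\end{proposition}

\begin{proof}
We choose a large $L$, then a small $\eta$, then a small $\rho_0$, and put $M=2/\sqrt{\rho_0}$. We use induction on $n$. For fixed $n$, we use induction on $i\ge0$, where $L^{-i-1}<\rho/\rho_0\le L^{-i}$. We may therefore assume that
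\[
|f^{-n}(B_{L\rho})|\le M\sqrt{L\rho},
\]
since this is trivial when $L\rho>\rho_0$. Put $u=|A|/2\rho$. Let $V\supset B_{L\rho}$ be given by Lemma \ref{children} at radius $L\rho$. For each $x\in f^{-n}(A)$, pull back $V$ along the orbit of $x$.

Consider first the points $x$ for which no time is singular. They lie in disjoint intervals that $f^n$ maps diffeomorphically onto $V$. By Lemma \ref{koebe}, their total measure is at most
\[
C\frac{|A|}{L\rho}\,|f^{-n}(B_{L\rho})|\le\frac{Cu}{\sqrt L}\,M\sqrt\rho\le\tfrac12M\sqrt\rho\,\omega(u),
\]
provided $L$ is large.

For any other $x$, let $n-m$ be the last singular time. Then $U_{n-m}$ is a child of $V$, say $(0,h_m)$. The point $f^{n-m}(x)$ belongs to $A_m=F_m^{-1}(A)\subset(0,h_m)$. Since $A_m$ is non-empty, $c_m<\rho$. The distortion of $G_m^{-1}$ on $B_{2\rho}$ is bounded, so
\[
|f(A_m)|\le Cu\,|G_m^{-1}((\rho,2\rho))|\le Cu\,h_m^\alpha .
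\]
Hence $|A_m|\le Cu^{1/\alpha}h_m$. The same holds for left children. By the induction on $n$ and Lemma \ref{children}, these points $x$ have total measure at most
\[
CM\omega(u)\sum\sqrt{h_m}\le C\eta\sqrt L\;M\sqrt\rho\,\omega(u),
\]
where the sum runs over the children on both sides. This is at most $\frac12M\sqrt\rho\,\omega(u)$ if $\eta$ is small.
\end{proof}

To control orbits away from $0$ we use the following result; see \cite{Man} and \cite[Chapter III]{MS}.

\begin{mane}
Let $g$ be a $C^2$ map of a compact interval. Let $\Lambda$ be a compact forward invariant set that contains no critical point, and whose periodic points are all hyperbolic repelling. Then $g$ is uniformly expanding on $\Lambda$.
\end{mane}

By the usual bounded distortion argument, the set of points that spend their first $\ell$ iterates in a small neighborhood of such a $\Lambda$ has measure exponentially small in $\ell$.

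Let $Y\subset(-1,1)$ be the set of points not attracted to an attracting cycle, and put $I=[v_+,v_-]$. For $\rho>0$ let $E_\ell(\rho)$ be the set of $x$ with $f^j(x)\in(Y\cap I)\setminus B_\rho$ for $0\le j\le\ell$. These sets are compact and decreasing in $\ell$. Modify $f$ inside $B_\rho$ to make it $C^2$, and apply the theorem to their intersection. We obtain $\theta<1$ and $C$, both depending on $\rho$, with
\begin{equation}\label{esc}
|E_\ell(\rho)|\le C\theta^\ell .
\end{equation}
In particular, almost every point of $Y$ enters every neighborhood of $0$.

\begin{lemma}\label{dens}
If $Z\subset Y$ is forward invariant and $|Z|>0$, then $0$ is a density point of $Z$. So any two such sets intersect.
\end{lemma}

\begin{proof}
Take a density point $x$ of $Z$ whose orbit avoids $0$ and enters every $B_\rho$. Fix $L\ge5$, let $\rho$ be small, and let $k$ be the first entry time of $x$ to $B_\rho$. By \eqref{sing}, the pull-back of $B_{L\rho}$ has no singular time. So an interval $W_\rho\ni x$ is mapped by $f^k$ onto $B_\rho$ with bounded distortion, and $|W_\rho|\le C/L$. Since $L$ is arbitrary, $|W_\rho|\to0$ as $\rho\to0$. Hence
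\[
|B_\rho\setminus Z|/|B_\rho|\le C|W_\rho\setminus Z|/|W_\rho|\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $f$ has an attracting cycle. By Lemma \ref{singer}, $Y$ misses a one-sided neighborhood of $0$. By Lemma \ref{dens}, $|Y|=0$. So $f$ is regular.

Suppose now that $f$ has no attracting cycle, so that $Y=(-1,1)$. We claim that $\sup_n|I\cap f^{-n}(A)|\to0$ as $|A|\to0$. Let $A_\ell$ be the set of $y\in B_{\rho_0}$ such that $f^\ell(y)\in A$ and $f^j(y)\notin B_{\rho_0}$ for $1\le j\le\ell$. Sorting points by their last visit to $B_{\rho_0}$ gives
\[
|I\cap f^{-n}(A)|\le|E_n(\rho_0)\cap f^{-n}(A)|+\sum_{\ell=0}^n|f^{-(n-\ell)}(A_\ell)| .
\]
By \eqref{esc} and \eqref{flat}, $|A_\ell|$ is exponentially small in $\ell$, uniformly in $A$. By Proposition \ref{ui}, the $\ell$-th term of the sum is at most $C(1+\ell)^{-2}$. For fixed $\ell$, the same proposition shows that this term tends to $0$ with $|A|$, uniformly in $n$. The first term is at most $C\theta^n$, and for fixed $n$ it tends to $0$ with $|A|$. The claim follows.

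Let $\mu$ be a weak limit of the Ces\`aro averages of the push-forwards of normalized Lebesgue measure on $I$. By the claim, $\mu$ is absolutely continuous. It gives no mass to the discontinuity, so it is invariant. By Lemma \ref{dens} it is ergodic, so its basin has positive Lebesgue measure. The complement of the basin is forward invariant, so it is a null set, again by Lemma \ref{dens}. Finally, Proposition \ref{ui} with $A=B_\rho$ gives $\mu(B_\rho)=O(\sqrt\rho)$.
\end{proof}

\section{Proof of Theorem \ref{A}}

Theorem \ref{A} is the combination of Theorems \ref{B} and \ref{C}. The two alternatives exclude each other, because the basin of an attracting cycle is open.

It remains to prove the corollary. A \emph{wandering interval} is an interval on which all iterates are defined, whose images are pairwise disjoint, and none of whose points is attracted to a cycle. A Lorenz map is \emph{infinitely renormalizable} if there are nested open intervals $J_k\ni0$ such that on each half of $J_k$ the first return map to $J_k$ is a single iterate of $f$, and both return times tend to infinity.

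\begin{proof}[Proof of Corollary \ref{cor}]
The family $t\mapsto f_{a+t,b-t}$ is monotone, since its $t$-derivative is $1-|x|^{\alpha_\pm}$. Being backward contracting with no neutral cycle is a Borel condition on $(a,b)$. By Theorem \ref{B} and Fubini's theorem, it holds for almost every $(a,b)$.

So it suffices to consider a map $f$ with this property. By Theorem \ref{C}, $f$ is regular or stochastic, and in particular it is not non-statistical. It has no wandering interval, because the orbits of the two halves of such an interval would contradict Lemma \ref{dens}.

Suppose that $f$ is infinitely renormalizable. If $|J_k|\to0$, the return of the longer half of $J_k$ contradicts backward contraction. Otherwise some interval $J$ lies in one half of every $J_k$. The images of this half are disjoint until it returns, so all the images of $J$ are pairwise disjoint.

Every point of $J$ returns to every $J_k$ infinitely often. If such a point were attracted to a cycle of period $q$, its returns to $J_k$ would eventually be at most $q$ apart. This is impossible for large $k$. So $J$ is a wandering interval, a contradiction.
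\end{proof}

\end{document}
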